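\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textit{(\roman*)}}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Automatic equivariant $\Z$-stability]{Automatic Equivariant $\Z$-stability for Actions of Amenable Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

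\begin{document}
\begin{abstract}
We show that an action of an amenable unitary tensor category on a separable C$^*$-algebra is equivariantly $\Z$-stable precisely when it fixes two orthogonal full elements of Kirchberg's central sequence algebra. We deduce that all actions of fusion categories and of countable amenable groups on separable $\Z$-stable C$^*$-algebras are equivariantly $\Z$-stable. For simple nuclear algebras the same holds for every amenable unitary tensor category.
\end{abstract}
\maketitle

\section{Introduction}

Absorption of the Jiang--Su algebra $\Z$ is the regularity property on which the classification of simple nuclear C$^*$-algebras rests, and its equivariant form is expected to play the same part for their symmetries. Szab\'o conjectured that every action of a countable amenable group on a separable simple nuclear $\Z$-stable C$^*$-algebra is equivariantly $\Z$-stable (\cite[Conjecture A]{Sz21}). This was proved for purely infinite algebras in \cite{Sz18kp}, and under restrictions on traces in \cite{MS12,Sz21,GHV,Wou}. Building on \cite{SW}, the recent preprint \cite{OAI} settles the unital stably finite case, and Gardella extends this to amenable actions of arbitrary countable groups (\cite{Gar}). The passage from tracial to norm information in these results goes through property (SI), and so relies on simplicity and nuclearity.

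Evington, Gir\'on Pacheco and Jones extended equivariant $\Z$-stability to actions $G$ of unitary tensor categories $\C$. They proved that it amounts to a unital embedding of $\Z$ into a subalgebra $F(A)^G$ of Kirchberg's central sequence algebra $F(A)$, and they constructed such an embedding for certain stationary AF-actions of fusion categories (\cite[Theorem 4.4 and Corollary 5.3]{EGJ}).

In this paper, we show that much less than a copy of $\Z$ is needed when $\C$ is amenable. It suffices that $F(A)^G$ contain two orthogonal positive elements which are full in $F(A)$ (Theorem \ref{thm:criterion}). We then prove that \emph{every} action of an amenable $\C$ on a separable $\Z$-stable C$^*$-algebra $A$ is equivariantly $\Z$-stable in each of the following cases (Theorem \ref{thm:automatic}):
\begin{enumerate}
\item $\C$ is a fusion category;
\item $\C$ is pointed, which covers ordinary, cocycle and anomalous actions of countable amenable groups;
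\item $A$ is simple and nuclear.
\end{enumerate}
In the first two cases $A$ need not be simple, unital or exact. The second case proves Szab\'o's conjecture in full and removes its hypotheses of simplicity and nuclearity (Corollary \ref{cor:groups}), while the third is the analogue of the conjecture for tensor categories. We expect that no case distinction is necessary, but we have not proved this: infinite non-pointed categories acting on non-simple or non-nuclear algebras remain open.

The obvious way to produce almost fixed central sequences is to average over a F{\o}lner set, but the average may be close to a scalar. We avoid this by averaging columns of products of commuting copies, for which the mean ergodic theorem turns all correlations into projections. The averages can then be normalised (Proposition \ref{prop:column}). The resulting columns have uncontrolled length, and we compress them to single elements using a quasirandom colouring of a complete bipartite graph (Lemma \ref{lem:colouring}). These two steps replace property (SI).

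Several other ingredients have earlier sources. Central limit arguments over commuting copies were brought to this problem in \cite{OAI}, and we use them with different variables. The final passage to $\Z$ follows the pattern of Matui and Sato, and Lemma \ref{lem:join} is a variant of \cite[Lemma 7.6]{KR}. For the trivial category and unital $A$, Theorem \ref{thm:criterion} also follows from the character criterion of \cite{OAIKR}. No result of \cite{OAI} or \cite{OAIKR} is used below.

\section{Preliminaries}

Throughout, $A$ is a non-zero separable C$^*$-algebra, $\C$ is a unitary tensor category with countably many isomorphism classes of simple objects, and $(G,J)$ is an action of $\C$ on $A$ in the sense of \cite{EGJ}. We write $XY$ for $X\otimes Y$, $d_X$ for the dimension of $X$, and $X\prec Y$ if $X$ embeds in $Y$. With $A_\infty=\ell_\infty(A)/c_0(A)$, put
\[
F=F(A)=(A_\infty\cap A')/(A_\infty\cap A^\perp).
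\]
Let $N=F(A)^G$ be the unital subalgebra given by the sequences with $\|x_n\rhd\xi-\xi\lhd x_n\|\to0$ for all $X$ and all $\xi\in G(X)$.

\begin{theorem}[{\cite[Theorem 4.4]{EGJ}}]\label{thm:EGJ}
The action is equivariantly $\Z$-stable, that is, cocycle conjugate to its tensor product with $\mathrm{id}_\Z$, if and only if $\Z$ embeds unitally in $N$.
\end{theorem}

The word \emph{full} always means full in $F$, and $\pi$ always denotes an irreducible representation of $F$. A \emph{splitting} is a positive contraction $h\in F$ such that $0$ and $1$ lie in the spectrum of every $\pi(h)$. By functional calculus, $N$ contains a splitting if and only if it contains two orthogonal full positive elements.

Tensoring the action with the compact operators changes neither $F$ nor $N$, so we assume this has been done. Each $G(X)$ is dualisable, hence full with compact left action (\cite{KPW}), and is therefore isomorphic to $A$ as a right module (\cite[Proposition 7.4]{Lance}). Replace $\C$ by an equivalent strict category with countably many objects. The action is then given by non-degenerate endomorphisms $\rho_X$ of $A$ with $\rho_{XY}=\rho_X\rho_Y$ and $\rho_1=\mathrm{id}$. A morphism $t$ becomes an intertwiner in $M(A)$, with $t\otimes1_Z$ corresponding to $t$ and $1_Z\otimes t$ to $\rho_Z(t)$.

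The unital C$^*$-algebra
\[
\A=\{x\in A_\infty: xA\cup Ax\subseteq\overline{AA_\infty A}\}/(A_\infty\cap A^\perp)
\]
contains $M(A)$, and each $\rho_X$ induces a unital endomorphism of $\A$. We have $F=\A\cap A'=\A\cap M(A)'$. Writing $\delta_X(x)=\rho_X(x)-x$, an element $x\in F$ lies in $N$ if and only if $\delta_X(x)=0$ for all $X$.

Fix standard solutions $R_X\in\Hom(1,\bar XX)$ and $\bar R_X\in\Hom(1,X\bar X)$ of the conjugate equations, and set
\[
\phi_X(x)=d_X^{-1}R_X^*\rho_{\bar X}(x)R_X,\qquad x\in\A.
\]
These maps are unital and completely positive, and they satisfy $\phi_X(x\rho_X(y))=\phi_X(x)y$ and $\phi_{XY}=\phi_Y\phi_X$. The map $\phi_X$ sends $\A\cap\rho_X(A)'$ into $F$, and on $F$ it is a convex combination of the $\phi_Z$ with $Z\prec X$ simple. The identities $y=\rho_X(R_X^*\rho_{\bar X}(y))\bar R_X$ and, for $y\in F$, $\rho_X(y)=\rho_X(R_X^*)\rho_X(y)\bar R_X$ give the Pimsner--Popa inequalities
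\begin{equation}\label{eq:PP}
x\le d_X^2\,\rho_X\phi_X(x),\qquad \rho_X(x)\le d_X^2\,\phi_{\bar X}(x)\qquad(x\in F_+).
\end{equation}
The second of these shows that, for $a,b\in F_+$,
\begin{equation}\label{eq:orth}
a\,\phi_{W\bar W}(b)=0\ \Longrightarrow\ a\,\rho_W\phi_W(b)=0\ \Longrightarrow\ \phi_W(a)\phi_W(b)=0.
\end{equation}

Passing to a subsequence along a strictly increasing map $r:\N\to\N$ defines a unital endomorphism $r^*$ of $\A$ which fixes $M(A)$ and commutes with all $\rho_X$. Let $D\subseteq F$ be a separable unital C$^*$-subalgebra. Using rapidly increasing maps $r_i$, we can choose \emph{copies} $D_i=r_i^*(D)$ and separable unital C$^*$-subalgebras $B_0\subseteq B_1\subseteq\cdots$ of $\A$, invariant under all $\rho_X$, such that
\[
D_i\subseteq B_i\cap B_{i-1}'.
\]
Here $B_0$ contains $A$, the morphisms of $\C$ and any prescribed separable set. We write $x^{(i)}=r_i^*(x)$. Note that $D_j$ commutes with $\rho_X(D_i)$ if $i<j$, but in general not if $i>j$. We always take $D$ to contain the elements under discussion, and to be so large that its full elements are full in $D$. A product of full elements from different copies is then full.

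We also use the usual \emph{diagonal argument}: countably many relations between bounded elements of $F$, which may involve the $\rho_X$ and $\phi_X$, have an exact solution if every finite subset of them has arbitrarily good approximate solutions.

For a non-empty finite set $\Phi\subseteq\Irr(\C)$, put
\[
|\Phi|=\sum_{X\in\Phi}d_X^2,\qquad \mu(X)=\frac{d_X^2}{|\Phi|},\qquad E=\sum_{X\in\Phi}\mu(X)\phi_X.
\]
Call $\Phi$ \emph{$(Y,\eps)$-F{\o}lner} if the set of $Z\in\Phi$ for which $ZY$ has a simple subobject outside $\Phi$ has $\mu$-measure at most $\eps$. The category is \emph{amenable} if such sets exist for all $Y$ and all $\eps>0$; this is the usual notion, by \cite{HI}. \emph{From now on $\C$ is amenable.}

\begin{lemma}\label{lem:folner}
Let $\Phi$ be $(Y,\eps)$-F{\o}lner. For simple $Z$, let $q_Z\in\Hom(ZY,ZY)$ be the projection onto the isotypic components belonging to $\Phi$. Then
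\begin{equation}\label{eq:folner}
\rho_YE(x)=\sum_{Z\in\Irr(\C)}\frac{d_Z^2}{|\Phi|}\,\phi_Z(xq_Z)\qquad(x\in F),
\end{equation}
and $\sum_{Z\in\Phi}\mu(Z)\phi_Z(q_Z)\ge1-\eps$. Consequently $\|\delta_YE(x)\|\le2\eps\|x\|$.
\end{lemma}

\begin{proof}
For simple $X$ and $Z$, let $(w_\alpha)$ be an orthonormal basis of isometries in $\Hom(X,ZY)$, and put $v_\alpha^*=\rho_{\bar Z}(\bar R_X^*w_\alpha^*)R_Z$. By Frobenius reciprocity, the $(d_Z/d_X)^{1/2}v_\alpha$ form an orthonormal basis of isometries in $\Hom(\bar Z,Y\bar X)$. The conjugate equations give $v_\alpha^*\rho_Y(R_X)=\rho_{\bar Z}(w_\alpha^*)R_Z$. Hence
\[
d_X^2\rho_Y\phi_X(x)=d_X\rho_Y(R_X^*)\rho_{Y\bar X}(x)\rho_Y(R_X)=\sum_{Z,\alpha}d_Z^2\,\phi_Z(w_\alpha xw_\alpha^*).
\]
As $x$ commutes with $w_\alpha$, summing over $X\in\Phi$ gives \eqref{eq:folner}. The inequality holds because $q_Z=1$ for all $Z\in\Phi$ outside a set of measure at most $\eps$. Thus $E$ and $\rho_YE$ both differ from $x\mapsto\sum_{Z\in\Phi}\mu(Z)\phi_Z(xq_Z)$ by completely positive maps of norm at most $\eps$.
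\end{proof}

If $\C$ is a fusion category and $\Phi=\Irr(\C)$, then $E$ is therefore a conditional expectation of $F$ onto $N$.

Traces on unital algebras are normalised, and a \emph{quasitrace} is a normalised $2$-quasitrace (\cite{BH,Haa}). Quasitraces form a compact convex set, are monotone and norm continuous, and are linear on commutative subalgebras. The kernel $\{x:\tau(x^*x)=0\}$ is an ideal. If $z^2=0$, then every quasitrace vanishes on $z+z^*$, since this element is approximately unitarily equivalent to its negative. We fix a free ultrafilter $\omega$ on $\N$.

\begin{lemma}\label{lem:quasi}
\begin{enumerate}
\item Let $\tau$ be an extreme trace or an extreme quasitrace on a C$^*$-algebra generated by commuting unital subalgebras $D_1,\dots,D_n$. Then $\tau(x_1\cdots x_n)=\prod_i\tau(x_i)$ for normal $x_i\in D_i$.
\item Let $D_i$ be copies of $D$, let $I_n\subseteq\N$ be finite sets with $|I_n|\to\infty$ along $\omega$, and let $\tau_n$ be a quasitrace on $C^*(D_i:i\in I_n)$. Then $x\mapsto\lim_\omega|I_n|^{-1}\sum_{i\in I_n}\tau_n(x^{(i)})$ is a trace on $D$.
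\end{enumerate}
\end{lemma}

\begin{proof}
(i) The completion with respect to $\tau$ is a finite AW$^*$-factor (\cite[Section 4]{Haa}). The closure $M_1$ of $D_1$ in it is again a factor, because its centre commutes with every $D_i$. So $M_1$ has a unique quasitrace. For positive $b\in C^*(D_2,\dots,D_n)$, the map $x\mapsto\tau(bx)$ is a multiple of a quasitrace on $M_1$, and hence equals $\tau(b)\tau(x)$. Now use linearity on commutative subalgebras, and induction.

(ii) The limit is a quasitrace. On a self-adjoint $x$, it is the value of the ultraproduct quasitrace on the sequence $|I_n|^{-1}\sum_{i\in I_n}x^{(i)}$. These sequences depend linearly on $x$ and commute in the ultraproduct, so the limit is additive.
\end{proof}

\section{Almost fixed columns of central sequences}

A \emph{column} is a finite family $u=(u_k)$ of elements, to which maps are applied entrywise. For columns with the same index set, put $\ip uw=\sum_ku_k^*w_k$ and $Q(u)=\ip uu$. The product of two columns is the column of all products of their entries. A \emph{mixture} of columns $u_1,\dots,u_r$ is the concatenation of the columns $t_s^{1/2}u_s$, for a probability vector $(t_s)$. Mixing forms convex combinations of inner products.

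Let $u$ be a column in $F$ with $Q(u)=1$, and take copies $u^{(i)}$ as above. Let $M$ be the bidual of $B=\overline{\bigcup_iB_i}$, to which the $\rho_X$ and $\phi_X$ extend normally. A column is \emph{$i$-late} if it is a mixture of products $u^{(i_1)}\cdots u^{(i_k)}$ with $k\geq1$ and $i<i_1<\dots<i_k$.

\begin{lemma}\label{lem:kernel}
There are projections $p_X\in M\cap\rho_X(M)'$ such that, for every $i$, the family $(p_X)_X$ is a pointwise weak$^*$ limit of families $(\ip v{\rho_X(v)})_X$ with $v$ $i$-late. They satisfy $p_1=1$, $tp_X=p_{X'}t$ for $t\in\Hom(X,X')$, and
\begin{equation}\label{eq:transitive}
p_Xp_{XW}=p_{XW}p_X=p_X\rho_X(p_W).
\end{equation}
\end{lemma}

\begin{proof}
The contraction $\theta_{X,i}=\ip{u^{(i)}}{\rho_X(u^{(i)})}$ commutes with $\rho_X(B_{i-1})$, so its weak$^*$ limit $\theta_X$ along $\omega$ commutes with $\rho_X(M)$. For $v=u^{(i_1)}\cdots u^{(i_k)}$ we have $\ip v{\rho_X(v)}=\theta_{X,i_1}\cdots\theta_{X,i_k}$, and iterated limits give $\theta_X^k$. By the mean ergodic theorem, the Ces\`aro means of these powers converge strongly to a projection $p_X$. Morphisms commute with $F$, which gives $tp_X=p_{X'}t$.

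The Gram matrices of the triples $v,\rho_X(v),\rho_{XW}(v)$ are positive, and hence so is their limit
\[
\begin{pmatrix}1&p_X&p_{XW}\\p_X&1&\rho_X(p_W)\\p_{XW}&\rho_X(p_W)&1\end{pmatrix}.
\]
Its quadratic form vanishes on $(p_X,-p_X,0)^T$, so the matrix annihilates this vector. The last row gives $p_{XW}p_X=\rho_X(p_W)p_X$. The right-hand side is self-adjoint, which proves \eqref{eq:transitive}.
\end{proof}

\begin{proposition}\label{prop:column}
Let $\eps>0$, let $\Phi$ be $(Y,\eps)$-F{\o}lner, and let $u$ be a column in $F$ with $Q(u)=1$. Then there is a column $w$ in $F$ with
\[
\|Q(w)-1\|\le\eps,\qquad Q(\delta_Yw)\le3\eps.
\]
It can be chosen to be a mixture of columns of the form
\begin{equation}\label{eq:form}
\sum_{X\in\Phi}\mu(X)\,\phi_X\big(u^{(i_1)}\cdots u^{(i_k)}c_X\big),
\end{equation}
where $i_1<\dots<i_k$, and the $c_X\in B_{i_1-1}\cap\rho_X(A)'$ are self-adjoint with $\|c_X\|^2\le|\Phi|$.
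\end{proposition}

\begin{proof}
For a late column $v$ and a family $c=(c_X)_{X\in\Phi}$ in $M$, put $w(v,c)=\sum_X\mu(X)\phi_X(vc_X)$. Let $v$ run through a net as in Lemma \ref{lem:kernel}. Since $v$ commutes with morphisms, $\ip v{\rho_W(w(v,c))}$ converges weak$^*$ to
\[
\Gamma_W(c)=\sum_{Z\in\Phi}\frac{\mu(Z)}{d_Z}\,\rho_W(R_Z^*)\,p_{W\bar Z}\,\rho_{W\bar Z}(c_Z)\,\rho_W(R_Z).
\]
It follows that
\begin{equation}\label{eq:limit}
\ip{w(v,c)}{\rho_Y(w(v,c'))}\to\sum_{X\in\Phi}\mu(X)\,\phi_X\big(c_X^*\,\Gamma_{XY}(c')\big).
\end{equation}
Write $[c,c']$ for this limit with $1$ in place of $Y$, so that $[c,c']^*=[c',c]$. Put $\nu_W=\Gamma_W(1)$. This is a positive contraction in the weak closure of $\bigcup_iB_i\cap\rho_W(A)'$. Since $p_{X\bar X}\bar R_X=\bar R_X$, we have $p_{X\bar X}\ge d_X^{-1}\bar R_X\bar R_X^*$, and the term $Z=X$ gives
\begin{equation}\label{eq:nu}
\nu_X\ge\mu(X)d_X^{-2}=|\Phi|^{-1}\qquad(X\in\Phi).
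\end{equation}

Call a family $(\eta_X)_{X\in\C}$ \emph{admissible} if it is a finite sum of families $\rho_X(S^*)p_{XV}\rho_X(S)$, with $S\in M$ and $V\in\C$. By Lemma \ref{lem:kernel}, such a family satisfies
\begin{equation}\label{eq:admissible}
t\eta_X=\eta_{X'}t,\qquad p_X\eta_{XW}=\eta_{XW}p_X=p_X\rho_X(\eta_W)
\end{equation}
for $t\in\Hom(X,X')$. Apply the first relation to $\rho_X(R_Z):X\to X\bar ZZ$, and the second to $p_{X\bar Z}$ and $\eta_{X\bar ZZ}$. This shows that $\nu_X$ commutes with $\eta_X$.

The family $\nu$ is itself admissible, and \eqref{eq:admissible} passes to $f(\nu)$ for continuous $f$. So
\[
p_{W\bar Z}\,\rho_{W\bar Z}(f(\nu_Z))\,\rho_W(R_Z)=p_{W\bar Z}\,f(\nu_{W\bar ZZ})\,\rho_W(R_Z)=p_{W\bar Z}\,\rho_W(R_Z)\,f(\nu_W),
\]
and therefore $\Gamma_W(f(\nu))=\nu_Wf(\nu_W)$. Using \eqref{eq:nu} and approximation, we obtain $\Gamma_W(\nu^{-1/2})=\nu_W^{1/2}$ for all $W$, and $\Gamma_Z(\nu^{-1})=1$ for $Z\in\Phi$. For $c=c'=\nu^{-1/2}$, it follows that $[c,c]=1$ and that the limit in \eqref{eq:limit} is
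\[
K=\sum_{X\in\Phi}\mu(X)\,\phi_X\big(\nu_X^{-1/2}\nu_{XY}^{1/2}\big).
\]

Let $q=(q_Z)$ be as in Lemma \ref{lem:folner} and put $\alpha_X=\Gamma_X(q)$. The families $\alpha_X$ and $\nu_{XY}$ are admissible, so they commute with $\nu_X$. We have $\alpha_X\le\nu_X$, since $\Gamma_X(1-q)\ge0$. We also have $\alpha_X\le\nu_{XY}$: the latter is the limit of $\ip v{\rho_X\rho_YE(v)}$, so by \eqref{eq:folner} it is a sum of positive terms which include those of $\alpha_X$. Hence
\[
\nu_X^{-1/2}\nu_{XY}^{1/2}\ge\nu_X^{-1/2}\alpha_X^{1/2}\ge\nu_X^{-1}\alpha_X,
\]
and so
\[
K\ge[\nu^{-1},q]=[q,\nu^{-1}]^*=\sum_{Z\in\Phi}\mu(Z)\phi_Z(q_Z)\ge1-\eps.
\]

By Kaplansky's theorem, we can approximate the $\nu_X^{-1/2}$ strongly by self-adjoint elements $c_X\in B_i\cap\rho_X(A)'$ with $\|c_X\|^2\le|\Phi|$, and then take $v$ to be $i$-late. Since
\[
Q(\delta_Yw)=Q(w)+\rho_Y(Q(w))-2\,\mathrm{Re}\ip w{\rho_Y(w)},
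\]
the point $(1,2-2K)$ lies in the weak$^*$ closure of the set of pairs $(Q(w),Q(\delta_Yw))$, where $w$ is a mixture of columns \eqref{eq:form}. This subset of $B\oplus B$ is convex, and $2-2K\le2\eps$. By the Hahn--Banach theorem it meets the open convex set $\{(x,y):\|x-1\|<\eps,\ y<3\eps\}$.
\end{proof}

The next lemma rearranges a column so that different entries involve different pairs of copies.

\begin{lemma}\label{lem:colouring}
Let $w$ be a column of length $m$ in $F$, let $Y\in\C$ and let $\eta>0$. Then there are $n\in\N$ and indices $k(i,j)$, $l(i,j)$, for $1\le i\le n<j\le2n$, such that the column
\[
y_{ij}=\tfrac mn\,w^{(i)}_{k(i,j)}\,w^{(j)}_{l(i,j)}
\]
satisfies
\[
\Big\|Q(y)-\frac1{n^2}\sum_{i,j}Q(w)^{(i)}Q(w)^{(j)}\Big\|\le\eta,\qquad\|Q(\delta_Yy)\|\le4\|Q(w)\|\,\|Q(\delta_Yw)\|+\eta.
\]
Suppose also that $e,g\in N$ are orthogonal positive contractions with $gw=w$, and that $v\in N$ satisfies $e^{(i)}v=v$ for all $i\le2n$. Then $x=\sum_{i,j}y_{ij}v$ satisfies
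\begin{equation}\label{eq:compress}
x^*x=v^*Q(y)v,\qquad\delta_Y(x)^*\delta_Y(x)=v^*Q(\delta_Yy)v.
\end{equation}
\end{lemma}

\begin{proof}
Identify the set of pairs $(k,l)$ with $\mathbb Z/m^2$. Identify the ranges of $i$ and $j$ with $(\mathbb Z/m^2)^r$, so that $n=m^{2r}$, and assign to $(i,j)$ the pair given by the dot product $i\cdot j$. If $\zeta\ne1$ is an $m^2$-th root of unity, the matrix $(\zeta^{i\cdot j})$ has norm at most $2^{-r/2}n$. Expanding in characters, the indicator matrix of those $(i,j)$ that are assigned a given pair is thus within $2^{-r/2}n$ of the matrix with all entries $m^{-2}$. So for any elements $a_{ik},b_{jl}\in\A$ of norm at most $C$,
\begin{equation}\label{eq:mixing}
\Big\|\frac{m^2}{n^2}\sum_{i,j}a_{i,k(i,j)}b_{j,l(i,j)}-\frac1{n^2}\sum_{i,j,k,l}a_{ik}b_{jl}\Big\|\le m^4C^22^{-r/2}.
\end{equation}
For large $r$ this gives the first estimate. For $a\in D_i$ and $b\in D_j$ we have $\delta_Y(ab)=\delta_Y(a)b+\rho_Y(a)\delta_Y(b)$. As $i<j$, the factors in each term commute with each other and with each other's adjoints. Hence
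\[
|\delta_Y(ab)|^2\le2|\delta_Y(a)|^2|b|^2+2\rho_Y(|a|^2)\,|\delta_Y(b)|^2,
\]
and two more applications of \eqref{eq:mixing} give the second estimate.

Finally, let $(i,j)\ne(i',j')$, say $i\ne i'$. Then $g^{(i)}$ is a left unit for $y_{ij}v$, and $e^{(i)}$ is a left unit for $y_{i'j'}v$. The same holds for their images under $\rho_Y$, since $e,g\in N$. So all cross terms in \eqref{eq:compress} vanish.
\end{proof}

\section{A fullness criterion for equivariant \texorpdfstring{$\Z$}{Z}-stability}

We begin with a way of combining square-zero elements, and with a uniform version of fullness.

\begin{lemma}\label{lem:join}
Let $s_1,\dots,s_n\in N$ be square-zero contractions which generate commuting C$^*$-algebras. Put $h_i=s_i^*s_i+s_is_i^*$ and $h=\max_ih_i$. Let $\lambda=\chi(h)$, where $\chi:[0,1]\to[0,1]$ is continuous, equal to $0$ on $[0,\frac14]$ and equal to $1$ on $[\frac12,1]$. Then there is $s\in N$ with $s^2=0$ and $s^*s+ss^*=\lambda$. Moreover, $sx=0$ whenever $(h_i-h/2)_+s_ix=0$ for all $i$.
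\end{lemma}

\begin{proof}
The $h_i$ are central in $C^*(s_1,\dots,s_n)$. Put $\beta_i=(h_i-h/2)_+$ and $\lambda_i=\lambda\beta_i/\sum_j\beta_j$. This is a continuous function of $(h_1,\dots,h_n)$, supported where $h_i\ge\frac18$. Let $U_i=\exp(\mathrm i\pi f(s_i^*s_i))$, where $f$ is real and continuous with $f(0)=0$ and $f=1$ on $[\frac18,1]$. Then $U_is_i=s_i$ and $\lambda_is_iU_i=-\lambda_is_i$. Hence the Jordan--Wigner elements
\[
c_i=U_1\cdots U_{i-1}(\lambda_i/h_i)^{1/2}s_i
\]
satisfy $c_ic_j+c_jc_i=0$ and $c_i^*c_j+c_jc_i^*=\delta_{ij}\lambda_i$. Take $s=\sum_ic_i$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Suppose that $A$ is $\Z$-stable. Let $0<\gamma\le1$ and let $m>6/\gamma$ be an integer. Let $c\in F_+$ satisfy $\|c\|\le3$, $\|\pi(c)\|\ge\gamma$ for all $\pi$, and $\tau(c)\ge\gamma$ for all quasitraces $\tau$ on $F$. Then there are contractions $z_1,\dots,z_m\in F$ with $\sum_kz_k^*cz_k\ge\gamma/2$.
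\end{lemma}

\begin{proof}
Every separable subalgebra of $F$ commutes with a unital copy of $\Z$, so the Cuntz semigroup of $F$ is almost unperforated by \cite[Theorem 4.5]{Ror}. The element $b=(c-\gamma/2)_+$ is full, and $d_\tau(b)\ge\gamma/6$ for every quasitrace $\tau$. Hence $[1]\le m[b]$ by \cite[Proposition 6.2]{ERS}. Write $1=\sum_{k\le m}y_k^*by_k$ and take $z_k=b^{1/2}y_k$.
\end{proof}

To make use of traces, we need elements on which both $\tau$ and $\tau\phi_X$ vanish, although the latter state need not be tracial.

\begin{definition}\label{def:separated}
Let $1\prec Y$. An element $z\in F$ is \emph{$Y$-separated} by a pair of orthogonal elements $e,f\in F_+$ if $z\in\overline{\rho_Y(e)\A\rho_Y(f)}$.

Let $\T$ be a set of states on $F$ which is closed under $\tau\mapsto\tau r^*$. The action \emph{separates on $\T$} if, for all $W\succ1$ and $\eta>0$, there are $W$-separated elements $v_1,\dots,v_m$ such that $a=\sum_kv_k^*v_k\le1$ and $\tau\phi_X(1-a)\le\eta$ for all $\tau\in\T$ and $X\prec W$.
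\end{definition}

Let $z$ be $Y$-separated by $(e,f)$. Compressing by an isometry in $\Hom(X,Y)$ shows that $z\in\overline{\rho_X(e)\A\rho_X(f)}$ for every $X\prec Y$. In particular, $z$ and $\phi_X(z)$ lie in $\overline{eFf}$ and have square zero. If $c\in\A$ commutes with $z$, then $zc=cz$ again lies in $\overline{\rho_X(e)\A\rho_X(f)}$.

Separated elements arise as follows. Suppose that $b,d\in F_+$, that $b$ is full, say $\sum_ky_k^*by_k=1$, and that $\phi_W(b)\phi_W(d)=0$. By \eqref{eq:PP}, the elements
\begin{equation}\label{eq:sepfamily}
v_k=b^{1/2}y_kd^{1/2}
\end{equation}
are $W$-separated by $(\phi_W(b),\phi_W(d))$, and $\sum_kv_k^*v_k=d$.

\begin{lemma}\label{lem:y}
Suppose that the action separates on $\T$. Let $Y\succ1$ and $\eps>0$. Then there is a self-adjoint $y\in F$ which is a finite sum of $Y$-separated elements, and there are $Q_0,Q_X\in F_+$ for $X\prec Y$, such that:
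\begin{enumerate}
\item $y^2-Q_0$ and $\phi_X(\delta_X(y)^2)-Q_X$ are finite sums of square-zero elements of $F$;
\item $Q_0\le1+\eps$, $Q_X\le\eps$, and $\tau(Q_0)\ge1-\eps$ for all $\tau\in\T$.
\end{enumerate}
The separating pairs for $y$ are, up to order, iterated copies of pairs provided by Definition \ref{def:separated}.
\end{lemma}

\begin{proof}
Let $\eps'>0$ be small and let $\Phi$ be $(Y,\eps')$-F{\o}lner. Choose $W$ containing $1$ and $XY$ for all $X\in\Phi$, and take $v_k$ and $a$ as in Definition \ref{def:separated}, with $\eta=\eps'/(3|\Phi|)$. Put $T=\sum_k(v_k+v_k^*)^2$, so that $T\ge a$, and let $C=\max(1,\|T\|)$. Let $u$ be the column with entries
\[
C^{-1/2}(v_k+v_k^*)^{(j)}\prod_{i<j}(1-T^{(i)}/C)^{1/2}\qquad(j\le L),
\]
together with one last entry $\Delta^{1/2}$, where $\Delta=\prod_{i\le L}(1-T^{(i)}/C)$. Then $Q(u)=1$, all entries are self-adjoint, and all but the last are sums of $W$-separated elements. Moreover,
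\[
\Delta\le\prod_{i\le L}(1-a^{(i)}/C)\le e^{-L/2C}+\frac2L\sum_{i\le L}(1-a^{(i)}).
\]
So for large $L$ we have $\tau E(\Delta)\le\eps'/|\Phi|$ for all $\tau\in\T$.

Apply Proposition \ref{prop:column} to $u$. Delete those entries of \eqref{eq:form} whose factor from $u^{(i_1)}$ is the copy of $\Delta^{1/2}$. By the Kadison--Schwarz inequality, they contribute at most $|\Phi|$ times a convex combination of elements $E(\Delta^{(i)})$ to $Q(w)$. The remaining column $w$ therefore satisfies $Q(w)\le1+\eps'$, $Q(\delta_Yw)\le3\eps'$ and $\tau(Q(w))\ge1-2\eps'$ for $\tau\in\T$. Its entries are self-adjoint, as the factors in \eqref{eq:form} commute. They are sums of $Y$-separated elements, because $\phi_X$ maps $\overline{\rho_{XY}(e)\A\rho_{XY}(f)}$ into $\overline{\rho_Y(e)\A\rho_Y(f)}$.

Let $(y_{ij})$ be the column given by Lemma \ref{lem:colouring} with error $\eps'$, and put
\[
y=\sum_{i,j}y_{ij},\qquad Q_0=\sum_{i,j}y_{ij}^2,\qquad Q_X=\sum_{i,j}\phi_X(\delta_X(y_{ij})^2).
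\]
Then (ii) holds if $\eps'$ is small enough. For the lower bound, use that the product of the commuting elements $1+\eps'-Q(w)^{(i)}$ and $1+\eps'-Q(w)^{(j)}$ is positive.

For (i), let $x$ and $x'$ be entries $y_{ij}$ with different indices. Then
\begin{equation}\label{eq:cross}
\phi_X(\delta_X(x)\delta_X(x'))=xx'+\phi_X(xx')-\phi_X(x)x'-x\phi_X(x').
\end{equation}
One factor of $x$ comes from a copy not used by $x'$. So $x$ is a sum of elements $zc$, where $z$ is $Y$-separated by some $(e,f)$, and both $c$ and $x'$ commute with $z$, $e$ and $f$. Thus $zcx'$, $\phi_X(zcx')$ and $\phi_X(zc)x'$ all lie in $\overline{eFf}$. The last term of \eqref{eq:cross} is treated symmetrically.
\end{proof}

\begin{lemma}\label{lem:gauss}
Suppose that the action separates on $\T$. Let $Y\in\C$ and $\eps>0$. Then there are self-adjoint $\xi,s\in F$ with $\|s\|\le1$ and $\|\delta_Y(s)\|\le\eps$ such that, for every trace $\tau\in\T$, we have
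\[
\tau(\xi^2)\le1+\eps,\qquad\|s-\sin\xi\|_{2,\tau}\le\eps,
\]
and the law of $\xi$ under $\tau$ is within $\eps$ of the standard normal law in the L\'evy metric. Moreover, $\xi$ is a sum of elements of sets $\overline{eFf}$, where the pairs $(e,f)$ are as in Lemma \ref{lem:y}.
\end{lemma}

\begin{proof}
Let $\Phi$ be $(Y,\eps/2)$-F{\o}lner. Apply Lemma \ref{lem:y} to $1\oplus\bigoplus_{X\in\Phi}X$ with a small tolerance $\eps'$, and put
\[
\xi=n^{-1/2}\sum_{i\le n}y^{(i)},\qquad s=E(\sin\xi).
\]
Then $\|\delta_Y(s)\|\le\eps$ by Lemma \ref{lem:folner}. Let $\tau\in\T$ be a trace. The argument following \eqref{eq:cross} applies to different copies of $y$. Since traces vanish on square-zero elements, we get $\tau(\xi^2)\le1+\eps'$ and $\tau\phi_X(\delta_X(\xi)^2)\le\eps'$ for $X\in\Phi$.

The seminorm $T\mapsto\tau\phi_X(T^*T)^{1/2}$ on $\A\cap\rho_X(A)'$ is unchanged under left multiplication by unitaries, and under right multiplication by unitaries in $\rho_X(F)$. We have
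\[
\delta_X(e^{\mathrm i\xi})=\mathrm i\int_0^1e^{\mathrm i(1-t)\xi}\,\delta_X(\xi)\,e^{\mathrm it\rho_X(\xi)}\,dt.
\]
With the Kadison--Schwarz inequality, this gives $\|\phi_X(e^{\mathrm i\xi})-e^{\mathrm i\xi}\|_{2,\tau}^2\le\eps'$. Hence $\|s-\sin\xi\|_{2,\tau}^2\le\eps'$.

Decompose the restriction of $\tau$ to $C^*(D_1,\dots,D_n)$ into extreme traces $\sigma$. By Lemma \ref{lem:quasi}(i) and Taylor's formula,
\[
\sigma(e^{\mathrm it\xi})=e^{-t^2v(\sigma)/2}+o(1),\qquad v(\sigma)=\frac1n\sum_i\sigma(Q_0^{(i)}),
\]
as $n\to\infty$, uniformly in $\sigma$ and locally uniformly in $t$. Here $v\le1+\eps'$, and $v$ has mean at least $1-\eps'$. So $|\tau(e^{\mathrm it\xi})-e^{-t^2/2}|\le2t^2\eps'+o(1)$. Choose $\eps'$ small and then $n$ large.
\end{proof}

The following is our strengthening of Theorem \ref{thm:EGJ}.

\begin{theorem}\label{thm:criterion}
Let $\C$ be an amenable unitary tensor category with countably many isomorphism classes of simple objects, and let $(G,J)$ be an action of $\C$ on a non-zero separable C$^*$-algebra $A$. The following are equivalent:
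\begin{enumerate}
\item the action is equivariantly $\Z$-stable;
\item $F(A)^G$ contains two orthogonal positive elements which are full in $F(A)$;
\item $F(A)^G$ contains a square-zero element which is full in $F(A)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii): This follows from Theorem \ref{thm:EGJ}, as $\Z$ is simple.

(iii)$\Rightarrow$(i): By functional calculus, there are a square-zero contraction $s_0\in N$ and a full $b\in N_+$ with $s_0^*s_0b=b$. Write $1=\sum_ky_k^*by_k$. Fix $Y$ and a small $\eps>0$, and apply Proposition \ref{prop:column} to $u=(b^{1/2}y_k)$. Each entry of the resulting column $w'$ has a copy of $s_0^*s_0$ as a left unit. Applying Lemma \ref{lem:join} to the copies of $s_0$ involved, we get a square-zero contraction $s\in N$ such that $H=s^*s+ss^*$ satisfies $Hw'=w'$. Let $w$ be the concatenation of $ss^*w'$ and $sw'$. Then
\[
Q(w)=Q(w'),\qquad Q(\delta_Yw)=Q(\delta_Yw'),\qquad Hw=w,\qquad sw=0.
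\]

Apply Lemma \ref{lem:colouring} to $w$ with error $\eps$, and Lemma \ref{lem:join} to $s^{(1)},\dots,s^{(2n)}$. The latter gives $S\in N$ with $S^2=0$ and $S^*S+SS^*=\lambda=\chi(\max_iH^{(i)})$. Let $e$ and $g$ be orthogonal functions of $H$ with values in $[0,1]$, where $e=1$ on $[0,\frac12]$ and $g(1)=1$. Then $v=(1-\lambda)^{1/2}$ satisfies $e^{(i)}v=v$ for all $i$. By \eqref{eq:compress}, the element $x=\sum y_{ij}v$ satisfies
\[
\|x^*x-(1-\lambda)\|=O(\eps),\qquad\|\delta_Y(x)\|^2=O(\eps).
\]
On the range of $y_{ij}v$ we have $H^{(i)}=H^{(j)}=1$, $s^{(i)}=s^{(j)}=0$, and $H^{(k)}\le\frac12$ for all other $k$. Hence $\lambda x=x$ and, by the last statement of Lemma \ref{lem:join}, $Sx=0$.

The diagonal argument now gives $S,x\in N$ with
\[
S^2=0,\qquad x^*x=1-S^*S-SS^*,\qquad SS^*x=x.
\]
So $SS^*$ and $S^*S$ are orthogonal and equivalent, and $1-SS^*-S^*S$ is Cuntz subequivalent in $N$ to $(SS^*-\frac12)_+$. By \cite[Proposition 5.1]{RW}, there is a unital $^*$-homomorphism from the dimension drop algebra $Z_{2,3}$ to $N$. Taking copies gives one from $Z_{2,3}^{\otimes\infty}$, which contains $\Z$ unitally by \cite[Theorem 1.1]{DT}. Now apply Theorem \ref{thm:EGJ}.

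(ii)$\Rightarrow$(iii): Let $h\in N$ be a splitting. Fix $Y$ and a small $\eps>0$.

\emph{Step 1: there is $x'\in F$ with $x'^2=0$, $\|\delta_Y(x')\|\le\eps$ and $\big|\|\pi(x')\|-1\big|\le\eps$ for all $\pi$.} Choose functions $a,a',b,b'$ of $h$ with values in $[0,1]$ such that $a(1)=b(0)=1$, $a'a=a$, $b'b=b$ and $a'b'=0$. Apply Proposition \ref{prop:column}, with a small tolerance, to a column $(b^{1/2}y_k)$ with $\sum y_k^*by_k=1$. If the first $r$ copies are used, put
\[
g=1-\prod_{i\le r}(1-b'^{(i)}),\qquad e=\prod_{i\le r}a'^{(i)},\qquad v_0=\prod_{i\le r}a^{(i)}.
\]
Then $gw=w$, $eg=0$ and $ev_0=v_0$. Apply Lemma \ref{lem:colouring} with $v=\prod_{i\le2n}v_0^{(i)}$, and put $x'=\sum y_{ij}v$. We have $vy_{ij}=0$, so $x'^2=0$. Also $\|\pi(v)\|=1$ for all $\pi$, so the estimates follow from \eqref{eq:compress}.

If $\C$ is a fusion category, take $Y$ to contain all simple objects, and let $E$ be the expectation onto $N$. Then $E(x')=E(\sum y_{ij})v$ has square zero and is within $\eps$ of $x'$, so it is full. This proves the theorem for fusion categories. The case of the trivial category shows that (ii) forces $A$ to be $\Z$-stable. We return to general $\C$.

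\emph{Step 2: for every trace $\tau$ on $F$, there is a square-zero contraction $x\in F$ with $\|\delta_Y(x)\|\le\eps$ and $\tau(x^*x)>\frac1{20}$.} Choose positive functions $d_0,d_1,b_0,b_1$ of $h$ with $d_0+d_1=1$, $b_id_i=0$ and each $b_i$ full. As these are fixed by every $\phi_W$, \eqref{eq:sepfamily} shows that the action separates on the set of all states, with pairs in $C^*(h)$. Take $\xi$ and $s$ from Lemma \ref{lem:gauss}, with a small tolerance. The copies of $h$ used in its construction generate a commutative algebra $D_0\subseteq N$. The expectation of $t\sin t$ under the standard normal law is $e^{-1/2}>0.6$, so we may assume that $\tau(\xi s)\ge0.55$ and $\|\xi\|_{2,\tau}\le1.1$.

Work in the GNS representation of $\tau$. The symmetries $1-2\,\mathrm{supp}(e)$, for the pairs $(e,f)$ that occur in $\xi$, generate a finite group in $D_0''$. Let $P$ be the average of conjugation over this group. Then $P(\xi)=0$, so $\tau(\xi s)=\tau(\xi(s-P(s)))$ and $\|s-P(s)\|_{2,\tau}\ge\frac12$. The average of $\|s-UsU\|_{2,\tau}^2$ over the group is $2\|s-P(s)\|_{2,\tau}^2$. So for some symmetry $U$ in the group,
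\[
\|U_+sU_-\|_{2,\tau}^2=\tfrac18\|s-UsU\|_{2,\tau}^2\ge\tfrac1{16}.
\]
Approximate $U$ strongly by a self-adjoint contraction $k\in D_0$ and put $x=k_+sk_-$.

\emph{Step 3: there is a square-zero contraction $x\in F$ with $\|\delta_Y(x)\|\le\eps$ and $\tau(x^*x)\ge\frac1{50}$ for all quasitraces $\tau$ on $F$.} By Step 2 and the minimax theorem, there are finitely many square-zero contractions $x_k$ with $\|\delta_Y(x_k)\|\le\eps$ such that the average of the numbers $\tau(x_k^*x_k)$ exceeds $\frac1{20}$ for every trace $\tau$ on $F$. By compactness, this remains true for all traces on some separable subalgebra $D$. Replace the family by the union of sufficiently many of its copies, and call the result $x_1,\dots,x_r$. By Lemma \ref{lem:quasi}(ii), we may then assume that $r^{-1}\sum_k\tau(x_k^*x_k)\ge\frac1{25}$ for all quasitraces $\tau$ on $F$.

Take new copies $D_i$ of a separable algebra containing $h$, commuting with the $x_k$. The support of the law of $h$ under any quasitrace on that algebra contains $0$ and $1$. So for each integer $l\ne0$, compactness bounds $|\tau(e^{\mathrm ilh})|$ away from $1$. By Lemma \ref{lem:quasi}(i), the law of $U=\prod_{i\le n}\exp(\mathrm ih^{(i)})\in N$ tends to Haar measure as $n\to\infty$, uniformly over the quasitraces on $C^*(D_1,\dots,D_n)$. For large $n$, there are thus orthogonal positive contractions $g_1,\dots,g_r\in C^*(U)$ with $\tau(g_k^2)\ge1/(2r)$ for all these quasitraces.

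Put $x=\sum_kg_kx_k$. This is a square-zero contraction with $\|\delta_Y(x)\|\le\eps$. If $\tau$ is a quasitrace on $F$, then $\tau(\,\cdot\,x_k^*x_k)$ is a multiple of a quasitrace on $C^*(D_1,\dots,D_n)$. Hence $\tau(x^*x)=\sum_k\tau(g_k^2x_k^*x_k)\ge\frac1{50}$.

\emph{Step 4.} Replace $x'$ by a copy which commutes with $C^*(x)$. Lemma \ref{lem:uniform} applies to $x^*x+x'^*x'$ with $\gamma=\frac1{50}$, which is independent of $Y$ and $\eps$. So the diagonal argument gives square-zero elements $x,x'\in N$, generating commuting C$^*$-algebras, such that $x^*x+x'^*x'$ is full. After functional calculus, they are contractions with $\max(\|\pi(x)\|,\|\pi(x')\|)=1$ for all $\pi$. Lemma \ref{lem:join} combines them into a full square-zero element of $N$.
\end{proof}

\section{Application to automatic \texorpdfstring{$\Z$}{Z}-stability}

Recall that $\C$ is \emph{pointed} if all its simple objects are invertible.

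\begin{theorem}\label{thm:automatic}
Let $\C$ be an amenable unitary tensor category with countably many isomorphism classes of simple objects, and let $A$ be a separable $\Z$-stable C$^*$-algebra. Suppose that one of the following holds:
\begin{enumerate}
\item $\C$ is a fusion category;
\item $\C$ is pointed;
\item $A$ is simple and nuclear.
\end{enumerate}
Then every action of $\C$ on $A$ is equivariantly $\Z$-stable.
\end{theorem}

By Theorem \ref{thm:criterion}, it suffices to find a splitting in $N$. Fix a unital copy of $\Z$ in $F$, and orthogonal positive elements $p,q$ of norm one in it.

\begin{proof}[Proof of Theorem \ref{thm:automatic}(i)]
Let $\Phi=\Irr(\C)$ and $\kappa=1/(2|\Phi|)$. Take a column $u=(q^{1/2}y_k)$ with $Q(u)=1$. By \eqref{eq:nu}, the weak$^*$ limit $\nu_1$ of the elements $\ip v{E(v)}$ is at least $2\kappa$. So the Hahn--Banach theorem gives a late column $v$ with $\mathrm{Re}\ip v{E(v)}\ge\kappa$. The column $w=E(v)$ lies in $N$, and $Q(w)=E(\ip vw)$, so $\kappa\le Q(w)\le1$.

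Let $b$ be the product of the copies $p^{(i)}$ over all indices $i$ used in $v$. Then $bv=0$, so $vv^*+b\otimes1\le1$ as matrices over $F$. Hence
\[
\ip w{bw}\le Q(w)-\ip wv\ip vw\le Q(w)-\kappa^2.
\]
Replacing $w$ by $wQ(w)^{-1/2}$, we obtain $Q(w)=1$ and $\ip w{bw}\le1-\kappa^2$.

Let $w_l$ and $b_l$ be the products of $l$ copies of $w$ and $b$. Then $Q(w_l)=1$ and
\[
\ip{w_l}{E(b_l)w_l}=E(\ip{w_l}{b_lw_l})\le(1-\kappa^2)^l.
\]
So the spectrum of every $\pi(E(b_l))$ meets $[0,(1-\kappa^2)^l]$. It also meets $[2\kappa,1]$, because $E(b_l)\ge b_l/|\Phi|$ and $\|\pi(b_l)\|=1$. For large $l$, some function of $E(b_l)\in N$ is a splitting.
\end{proof}

For the other two cases we use the following observation.

\begin{lemma}\label{lem:pair}
Suppose that for every object $V$ there are full $a,b\in F_+$ with $a\phi_V(b)=0$. Then the action separates on the set of all states. Moreover, for all $Y$ and $\eps>0$ there is a splitting $h\in F$ with $\|\delta_Y(h)\|\le\eps$.
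\end{lemma}

\begin{proof}
Given $V$, \eqref{eq:orth} provides full $a,b$ with $\phi_V(a)\phi_V(b)=0$. Apply the diagonal argument to the roots of $\phi_V(a)$, keeping track of $a$, $b$ and the elements that witness their fullness. We may thus assume that there is a positive contraction $t\in F$ with $t\phi_V(a)=\phi_V(a)$ and $t\phi_V(b)=0$.

Taking $V=W\bar W$, \eqref{eq:orth} shows that \eqref{eq:sepfamily} applies to the pairs $(a,1-t)$ and $(b,t)$. This proves the first claim. For the second, let $\Phi$ be $(Y,\eps/2)$-F{\o}lner and take $V=\bigoplus_{X\in\Phi}\bar X$. By \eqref{eq:PP}, $t\rho_X(a)=\rho_X(a)$ and $t\rho_X(b)=0$ for $X\in\Phi$. So $h=E(t)$ satisfies $ha=a$ and $hb=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:automatic}(ii)]
For simple $g$, the map $\phi_g$ is an automorphism of $F$ with inverse $\rho_g$. If $g_1,\dots,g_r$ are the simple subobjects of $V$, then $a=\prod_i\phi_{g_i}(p)^{(i)}$ and $b=\prod_iq^{(i)}$ are full, and $a\phi_V(b)=0$. So Lemma \ref{lem:pair} applies.

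Put $f_\pm(t)=(\pm\cos\pi t)_+$, and let $\zeta$ be a standard normal random variable. The law of $\sin\zeta$ has support $[-1,1]$, so there is $0<\gamma<\frac12$ with $\mathbb Ef_\pm(\sin\zeta+t)\ge2\gamma$ for all real $t$.

Fix $Y$ and $\eps>0$, and let $\Phi$ be $(Y,\eps)$-F{\o}lner. Take $y$ from Lemma \ref{lem:y} for $1\oplus\bigoplus_{g\in\Phi}g$, the set of all states, and a small tolerance $\eps'$. Write $y$ as a sum of elements $z+z^*$ with $z^2=0$, and let $L$ be the real span of these elements and their images under the $\phi_g$, $g\in\Phi$. Choose $D$ to contain all these square-zero elements and those of Lemma \ref{lem:y}(i). Then every trace $\sigma$ on $D$ vanishes on $L$ and satisfies
\begin{equation}\label{eq:variance}
|\sigma(y^2)-1|\le\eps',\qquad\sigma((\phi_g(y)-y)^2)\le\eps'\quad(g\in\Phi).
\end{equation}
For $x\in L$, put $U_n(x)=\exp\big(\mathrm in^{-1/2}\sum_{i\le n}x^{(i)}\big)$, and let
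\[
s_n=E(\mathrm{Im}\,U_n(y))=\sum_{g\in\Phi}\mu(g)\,\mathrm{Im}\,U_n(\phi_g(y)).
\]
We claim that, if $\eps'$ is small enough, there is $n$ such that
\begin{equation}\label{eq:spread}
\tau(f_\pm(s_n+t))\ge\gamma
\end{equation}
for all real $t$ and all quasitraces $\tau$ on $C^*(D_1,\dots,D_n)$.

It suffices to consider a sequence of extreme quasitraces $\tau_n$ and to find the limit along $\omega$ of the law of $s_n$. Let $\sigma$ be the trace given by Lemma \ref{lem:quasi}(ii) for $I_n=\{1,\dots,n\}$. Let $\tau$ be the ultraproduct quasitrace, and work modulo its kernel. For $x,x'\in L$, the Baker--Campbell--Hausdorff formula in each copy gives
\[
U_n(x)U_n(x')=U_n(x+x')\exp\Big(-\frac1{2n}\sum_{i\le n}[x,x']^{(i)}\Big)+O(n^{-1/2})
\]
in norm. By Lemma \ref{lem:quasi}(i), the average of the commutators converges in the $2$-seminorm to $\sigma([x,x'])=0$. So $x\mapsto U(x)=(U_n(x))_n$ is a unitary representation of the group $L$, and $\tau$ is a state on the commutative algebra it generates.

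For $x\in L$ and $\eta>0$, the indices $i$ with $|\tau_n(x^{(i)})|>\eta$ have density zero along $\omega$. Otherwise Lemma \ref{lem:quasi}(ii) would give a trace on $D$ that does not vanish on $x$. By Lemma \ref{lem:quasi}(i) and Taylor's formula,
\[
\tau(U(tx))=e^{-t^2\sigma(x^2)/2}\lim_\omega e^{\mathrm it\beta_n(x)},\qquad\beta_n(x)=n^{-1/2}\sum_{i\le n}\tau_n(x^{(i)}).
\]
On the elements spanning $L$ we have $\beta_n=0$. So $U$ is continuous in the $2$-seminorm along these directions, and hence on $L$. By Bochner's theorem, $\tau\circ U$ is the characteristic function of a random linear functional $\xi$ on $L$. By the displayed formula, each $\xi(x)$ is normal with variance $\sigma(x^2)$. Its mean is linear in $x$ and vanishes on a spanning set, so it is zero. Thus the law of $s_n$ tends to that of $\sum_g\mu(g)\sin\xi(\phi_g(y))$. By \eqref{eq:variance}, this variable is within $O(\sqrt{\eps'})$ in $L^2$ of one with the law of $\sin\zeta$. This proves the claim.

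Take a splitting $h$ with $\|\delta_Y(h)\|\le\eps$ from Lemma \ref{lem:pair}. Let $\bar h$ be the average of eight copies of $h$, all commuting with $D_1,\dots,D_n$, and put $H=s_n+2\bar h$. Then $\|\delta_Y(H)\|\le4\eps$. By \eqref{eq:spread} and Lemma \ref{lem:quasi}(i), $\tau(f_\pm(H))\ge\gamma$ for all quasitraces $\tau$ on $F$. If $t$ lies in the spectrum of $\pi(s_n)$, then $t+j/4$ lies in the spectrum of $\pi(H)$ for $j=0,\dots,8$, since the copies of $h$ are splittings of their own algebras. So $\|\pi(f_\pm(H))\|\ge\gamma$. As $\gamma$ is independent of $Y$ and $\eps$, Lemma \ref{lem:uniform} and the diagonal argument give a self-adjoint $H\in N$ for which the orthogonal elements $f_\pm(H)$ are full.
\end{proof}

The last case uses known facts about the ultrapower version $F_\omega(A)$ of $F(A)$. Relations in $F_\omega(A)$, including fullness, can be transferred to $F$ by passing to a subsequence. A simple nuclear $\Z$-stable C$^*$-algebra is purely infinite or has a non-zero densely finite trace (\cite{Ror}). In the latter case, our stable algebra $A$ has a hereditary subalgebra $A_0$ on which all densely finite traces are bounded, and for which $T(A_0)$ is compact and non-empty (\cite[Section 2]{CE}). We extend the elements of $T(A_0)$ to $A$.

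\begin{lemma}\label{lem:known}
In this situation, let $c=(c_n)\in F_\omega(A)_+$ and $\gamma>0$. Suppose that $\lim_\omega\sigma_n(kc_n)\ge\gamma\lim_\omega\sigma_n(k)$ for all $k\in(A_0)_+$ and all sequences $\sigma_n\in T(A_0)$. Then $c$ is full in $F_\omega(A)$.
\end{lemma}

\begin{proof}
The quotient of $F_\omega(A)\cong F_\omega(A_0)$ by its trace-kernel ideal $I$ is the relative commutant of $A_0$ in its uniform tracial ultrapower (\cite[Section 1]{SW}). This algebra has strict comparison by traces, and its traces lie in the closed convex hull of the traces $\tau(k\,\cdot\,)/\tau(k)$ with $\tau$ a limit trace (\cite[Theorem I and Section 4]{CETWW}, \cite[Proposition 2.5]{CETW}). So $c$ is full modulo $I$, and the ideal generated by $c$ contains a positive contraction $f$ with $1-f\in I$. Property (SI) (\cite[Theorem B]{Sz21}) gives $t$ with $t^*t=1-f$ and $ft=t$. Hence that ideal contains $1$.
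\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:automatic}(iii)]
Suppose first that $A$ is purely infinite. Then $F_\omega(A)$ is simple and purely infinite (\cite{Kir}), and $F$ has no quasitraces. Given $V$ and orthogonal positive elements $b_1,\dots,b_m\in F_\omega(A)$ of norm one, we have $\sum_j\phi_V(b_j)\le1$. So $\|a\phi_V(b_j)\|\le2/m$ for some $j$ and some positive $a$ of norm one. The diagonal argument gives positive $a,b$ of norm one with $a\phi_V(b)=0$, and these are full by simplicity. Thus Lemma \ref{lem:pair} applies. Lemma \ref{lem:uniform}, applied to $(2h-1)_\pm$, and the diagonal argument now give a splitting in $N$.

Suppose next that $A$ has traces. Fix a non-zero positive $k_0$ in the Pedersen ideal $\Ped(A)$, and for $x\in F_+$ put
\[
\ell(x)=\limsup_n\sup_{\sigma\in T(A_0)}\sigma(k_0x_n).
\]
By simplicity, changing $k_0$ changes $\ell$ by at most a constant factor. For fixed $X$, the traces $\sigma\rho_{\bar X}$ are uniformly bounded multiples of elements of $T(A_0)$. For a positive contraction $x\in F$, the element $y=d_X^{-1/2}\rho_{\bar X}(x^{1/2})R_X$ satisfies
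\[
y^*y=\phi_X(x),\qquad yy^*\le\rho_{\bar X}(x),\qquad yk_0=\rho_{\bar X}\rho_X(k_0)\,y.
\]
So if $f(0)=0$, the trace property converts $\sigma(k_0f(y^*y))$ into $\sigma(\rho_{\bar X}\rho_X(k_0)f(yy^*))$ along representing sequences. It follows that there is a constant $C_X$ with
\begin{equation}\label{eq:rank}
\ell(\phi_X(x))\le C_X\ell(x),\qquad\ell(\phi_X(x)^{1/m})\le C_X\ell(x')
\end{equation}
for all $m\in\N$ and all positive contractions $x'\in F$ with $x'x=x$.

Let $\T$ be the set of traces $x\mapsto\lim\sigma_n(kx_n)/\lim\sigma_n(k)$ on $F$. Here the limit is along any free ultrafilter, $\sigma_n\in T(A_0)$, and $k$ lies in a given finite set of non-zero elements of $\Ped(A_0)_+$. We claim that the action separates on $\T$. Given $W$, put $V=W\bar W$. Choose positive contractions $b\ne0$ and $b'$ in $\Z\subseteq F$ with $b'b=b$ and with $b'$ of trace at most $\eta$. Then $b$ is full and $\ell(b')=O(\eta)$. Apply the diagonal argument to the roots of $\phi_V(b)$, using \eqref{eq:rank}. After replacing $b$ by a copy, we obtain a positive contraction $t$ with $t\phi_V(b)=\phi_V(b)$ and $\ell(t)=O(\eta)$. By \eqref{eq:orth}, we can apply \eqref{eq:sepfamily} with $d=1-t$. By \eqref{eq:rank}, $\tau\phi_X(t)=O(\eta)$ for $\tau\in\T$ and $X\prec W$, with a constant independent of $\eta$. This proves the claim.

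Apply Lemma \ref{lem:gauss} with increasing objects $Y$, tolerances tending to zero, and increasing finite sets of elements $k$ whose union is dense in $(A_0)_+$. A diagonal sequence gives a self-adjoint $s=(s_n)\in N$ such that
\[
\lim_n\sup_{\sigma\in T(A_0)}\big|\sigma(k(s_n)_\pm)-\gamma\sigma(k)\big|=0
\]
for all $k\in(A_0)_+$, where $\gamma=\mathbb E(\sin\zeta)_+>0$ for a standard normal $\zeta$. By Lemma \ref{lem:known}, after passing to a subsequence the orthogonal elements $s_\pm\in N$ are full.
\end{proof}

For group actions, $F(A)^G$ is the fixed point algebra of $F(A)$ (\cite[Section 3]{EGJ}), and we obtain the following.

\begin{corollary}\label{cor:groups}
A countable discrete group $\Gamma$ is amenable if and only if every action $\alpha$ of $\Gamma$ on a separable $\Z$-stable C$^*$-algebra $A$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_\Z$. In that case $A\rtimes_\alpha\Gamma$ is $\Z$-stable.
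\end{corollary}

\begin{proof}
If $\Gamma$ is amenable, Theorems \ref{thm:automatic}(ii) and \ref{thm:EGJ} embed $\Z$ unitally in $F(A)^\alpha$. This gives the cocycle conjugacy by \cite[Corollary 3.8]{Sz18}, and hence $A\rtimes_\alpha\Gamma\cong(A\rtimes_\alpha\Gamma)\otimes\Z$. If $\Gamma$ is not amenable, the Bernoulli shift on $\Z^{\otimes\Gamma}$ is not equivariantly $\Z$-stable by \cite{GL}.
\end{proof}

Simple non-elementary AF-algebras are $\Z$-stable. So Theorem \ref{thm:automatic}(iii) applies to all actions of amenable categories on them, whether or not these are of the stationary inductive limit type studied in \cite[Section 5]{EGJ}.

\end{document}
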